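\documentclass[10pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathbb F}
\def\sm{\smallsetminus}
\def\wt{\widetilde}
\def\wh{\widehat}

\begin{document}

\title{Undecidability of exotic surface links in the 4--sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm decides whether two topologically isotopic links of closed orientable surfaces in the standard 4-sphere are smoothly isotopic. More precisely, we encode the word problem of any finitely presented group in the smooth classification of surface links lying in a single topological isotopy class.
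\end{abstract}

\maketitle

\section{Introduction}

We prove that surfaces in the 4-sphere cannot be algorithmically classified up to smooth isotopy, even after their topological isotopy class is fixed. In this paper a \emph{surface link} is a smooth, closed, orientable, possibly disconnected surface in the standard $S^4$. Two surface links form an \emph{exotic pair} if a topological ambient isotopy carries one to the other, but no diffeomorphism of $S^4$ does.

Exotic nonorientable surfaces in $S^4$ go back to Finashin--Kreck--Viro \cite{FKV}; see also Miyazawa \cite{Miy}. Exotic orientable surfaces with boundary in $B^4$ were found by Juh\'asz--Miller--Zemke \cite{JMZ} and Hayden \cite{Hay}. Hayden, Kjuchukova, Krishna, Miller, Powell and Sunukjian \cite{HKKMPS} then produced exotic Brunnian links in $B^4$, and singled out the closed orientable case in $S^4$ as a fundamental question. A recent preprint \cite{OAI} announces a smoothly knotted 2-sphere with infinite cyclic knot group; we do not use it.

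These works construct examples and find invariants that tell them apart. Our main result shows that, for closed orientable links in $S^4$, no computable invariant can tell all exotic pairs apart.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely presented group. There is an algorithm that assigns a surface link $F_w\subseteq S^4$ to each word $w$ in the generators of $G$, with the following properties. Write $F_1$ for the link assigned to the empty word.
\begin{enumerate}[$(i)$]
\item All the links $F_w$ are topologically ambiently isotopic.
\item If $w=1$ in $G$, then $F_w$ is smoothly isotopic to $F_1$.
\item If $w\neq 1$ in $G$, then $F_w$ and $F_1$ form an exotic pair.
\end{enumerate}
\end{theorem}

Taking $G$ to have unsolvable word problem \cite{Nov,Boo} gives the following.

\begin{theorem}\label{thm:undecidable}
There is a surface link in $S^4$ for which no algorithm decides whether a given link, known to be topologically isotopic to it, is smoothly isotopic to it.
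\end{theorem}

Here is the plan of the proof. We start with a link $F$ whose exterior contains tori $T_w=\beta\times c_w$, one for each word. The link $F_w$ is obtained by knot surgery on $T_w$. The curve $\beta$ bounds a disk in the exterior, and this makes the surgery topologically trivial. Part of the exterior is a surface bundle whose monodromy group is Mihailova's subgroup of a product of two free groups. When $w=1$, dragging a boundary circle of the base around a loop carries $T_1$ to $T_w$.

The obstruction comes from infinite covering spaces. One component of $F$ runs along the curve $c_1$, and we consider covers of the exterior of the rest in which this component has a compact lift. For $F_1$, such a cover contains a compact lift of the knot surgery, which cannot embed essentially in a closed symplectic manifold. For $w\ne1$ we build such a cover in which every lift of $T_w$ is a cylinder and every compact subset embeds in a closed symplectic manifold.

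The delicate point is the disk bounded by $\beta$. We obtain it from a positive Hopf band, which must be completed to a closed orientable link in $S^4$ without spoiling the symplectic embeddings. This is done with the lantern relation in Section~\ref{sec:hopf}.

\subsection{Consequences}

\begin{corollary}\label{cor:main}
Let $G$ have unsolvable word problem.
\begin{enumerate}[$(i)$]
\item The links $F_w$ include an infinite family of pairwise exotic surface links.
\item Every computable diffeomorphism invariant of pairs $(S^4,F)$ with values in $\mathbb N$ takes the same value on some exotic pair $F_1,F_w$.
\item If ZFC is consistent, there is an exotic pair $F_1,F_w$ whose smooth inequivalence cannot be proved in ZFC.
\end{enumerate}
\end{corollary}

\subsection{Relation to earlier work}
Markov \cite{Mar} proved that closed 4-manifolds cannot be classified algorithmically. Nabutovsky--Weinberger \cite{NW} and Gonz\'alez-Acu\~na--Gordon--Simon \cite{GGS} proved unsolvability results for higher-dimensional knots and for knot groups, and Dunfield--Kegel--Li--Ren \cite{DKLR} showed that certain trisection invariants are uncomputable. Those arguments separate examples by their fundamental groups. In Theorem~\ref{thm:main} all the pairs $(S^4,F_w)$ are homeomorphic.

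We borrow several ideas. The modification of $F$ is Fintushel--Stern knot surgery \cite{FS}, in a form that combines Finashin's annulus rim surgery \cite{Fin} with Kim's twisted rim surgery \cite{Kim}. As in \cite{JMZ,HKKMPS}, a disk in the exterior gives topological triviality. Finite covers were used to separate knot surgeries in \cite{FS2}, and infinite covers to detect exotic structures in \cite{DHHRS}. Our folded sphere bundles are modelled on the quotients by complex conjugation in \cite{FKV}.

\subsection{Open problems}
Our links have many components, some of high genus, and they are not Brunnian. We do not settle the following.
\begin{enumerate}
\item Does Theorem~\ref{thm:undecidable} hold for a connected surface, or for a 2-sphere?
\item Does it hold for Brunnian links?
\end{enumerate}

\subsection{Organization}
Section~\ref{sec:surgery} collects facts about knot surgery, and Section~\ref{sec:obstruction} introduces the obstruction. Section~\ref{sec:hopf} completes a Hopf band to a closed link. Section~\ref{sec:construction} constructs the links $F_w$, and Section~\ref{sec:distinguish} distinguishes them and proves the results above.

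\subsection{Conventions}
\begin{itemize}[leftmargin=.8cm]
\item Manifolds and maps are smooth unless stated otherwise, and corners are rounded. An open tubular neighborhood is denoted by $\nu$.
\item Homology and cohomology have rational coefficients unless others are indicated.
\item A link is given to an algorithm as a triangulation of the pair $(S^4,F)$. In these dimensions, smooth and locally flat PL equivalence agree.
\item We use freely that every diffeomorphism of $S^1\times S^2$ extends over $S^1\times B^3$ \cite{LP}.
\end{itemize}

\section{Background on knot surgery}\label{sec:surgery}

Fix the knot $J=5_2\,\#\,{-5_2}$. It is doubly slice \cite{Zee}, and $\Delta_J(t)=(2t-3+2t^{-1})^2$. Let $V_J$ be its exterior, with meridian $\mu$ and longitude $\lambda$. Put $Q_J=S^1\times V_J$, and let $s$ denote the circle factor. For the unknot $U$ we have $V_U=S^1\times D^2$ and $Q_U=T^2\times D^2$. There is a \emph{collapse map} $V_J\to V_U$ that is the identity on the boundary and an isomorphism on integral homology.

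Let $T$ be a torus in an oriented 4-manifold $M$, with a tubular neighborhood $T\times D^2$ and a basis $\beta,c$ of $H_1(T;\Z)$. Identify $T\times D^2$ with $Q_U$ so that
\[
s=\beta+c,\qquad \mu=\beta,\qquad \lambda=\partial D^2 .
\]
Replacing $Q_U$ by $Q_J$ gives the \emph{knot surgery} $M_J$. The collapse map $M_J\to M$ is an isomorphism on homology.

\begin{lemma}\label{lem:smooth}
Suppose that $T=S^1\times c\subseteq S^1\times B^3\subseteq M$, where $c$ is an unknot with its Seifert framing and $\beta=S^1\times\{pt\}$. Then $M_J$ is diffeomorphic to $M$ by a map that is the identity outside $S^1\times B^3$.
\end{lemma}

\begin{proof}
Choose $g\colon V_J\to S^1$ extending the $\mu$-coordinate of the boundary. The diffeomorphism $(\theta,x)\mapsto(\theta-g(x),x)$ of $Q_J$ fixes $s$ and $\lambda$ and sends $\mu$ to $\mu-s$. So we may instead glue with $s=\beta+c$ and $\mu=-c$.

Take $c$ to be round, and retrivialize $S^1\times B^3$ by a loop of rotations about the axis of $c$, so that $\beta+c$ becomes the circle factor. The surgery is now the product of $S^1$ with the operation that replaces $\nu c\subseteq B^3$ by $V_J$, gluing $\mu$ to a longitude of $c$ and $\lambda$ to a meridian. This operation returns a 3-ball, which is diffeomorphic to $B^3$ rel.\ boundary.
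\end{proof}

\begin{lemma}\label{lem:top}
Suppose that $\beta\times\{pt\}\subseteq T\times\partial D^2$ bounds a properly embedded disk in $M\sm\nu T$. Then $M_J$ is homeomorphic to $M$ by a map that is the identity outside a neighborhood of $T$ and this disk. Moreover, $\pi_1(V_J)\to\pi_1(M_J)$ is trivial.
\end{lemma}

\begin{proof}
The last statement holds because $\mu$ normally generates $\pi_1(V_J)$. A neighborhood of the disk is a 2-handle $h$ attached along $\mu$. Let $V$ be the exterior of a concordance from $J$ to $U$. Then $(S^1\times V)\cup(h\times I)$ is a cobordism rel.\ boundary from $Q_J\cup h$ to $Q_U\cup h$. All three spaces have fundamental group $\Z$, generated by $s$.

The inclusions of $V_J$ and $V_U$ in $V$ are integral homology equivalences. Hence the inclusions of the two ends of the cobordism induce homology isomorphisms on universal covers, and we have an $h$-cobordism. Since $\Z$ is a good group with trivial Whitehead group, it is a topological product rel.\ boundary \cite[Theorem 7.1A]{FQ}.
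\end{proof}

\begin{lemma}\label{lem:cylinder}
For every $n$ there is an embedding $[-n,n]\times V_J\to\R\times V_U$ that is the identity on $[-n,n]\times\partial V_J$. It is homotopic to the collapse map relative to this subset.
\end{lemma}

\begin{proof}
An unknotted 2-sphere in $S^4$ meets the equator $S^3$ in $J$. Remove a small ball centered on this sphere from each side of $S^3$. The exterior of the remaining annulus is $I\times V_U$, and it contains a bicollar of $V_J$. After an isotopy, the bicollar of $\partial V_J$ is a union of level tori. The curve $\mu$ goes to a meridian and $\lambda$ goes to a null-homologous curve, so we may rescale and reflect to get the required embedding. The homotopy exists because $V_U$ is a $K(\Z,1)$ and $H^1(V_J,\partial V_J;\Z)=0$.
\end{proof}

The next proposition is our only use of gauge theory. It is the argument of Fintushel and Stern \cite{FS} for knots with non-monic Alexander polynomial.

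\begin{proposition}\label{prop:sw}
If $Q_J$ embeds in a closed symplectic 4-manifold $X$ with $b^+(X)\geq2$, then the torus $S^1\times\mu$ is zero in $H_2(X)$.
\end{proposition}

\begin{proof}
Suppose not, and let $t$ be the Poincar\'e dual of this torus. Let $X'$ be obtained from $X$ by replacing $Q_J$ with $Q_U$; it has the same homology and intersection form. In the integral group ring of $H^2(X;\Z)/\text{torsion}$, the Seiberg--Witten invariants satisfy
\[
SW_X=\pm SW_{X'}\cdot\Delta_J(t^2).
\]
This is the knot surgery formula \cite{FS}. For an arbitrary rationally essential torus with trivial normal bundle, it follows from \cite{MT} and the gluing theorem of \cite{Tau3}.

Grade the group ring by pairing with the symplectic class. By Taubes \cite{Tau1,Tau2}, the top-degree part of $SW_X$ is a single monomial with coefficient $\pm1$. It is divisible by the top-degree part of $\Delta_J(t^2)$, which is either $4t^{\pm4}$ or all of $\Delta_J(t^2)$. Neither is a unit, which is a contradiction.
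\end{proof}

\section{An obstruction from covering spaces}\label{sec:obstruction}

\subsection{Symplectically covered links}
Let $F$ be a surface link with a unique component $N$ of largest genus, and assume this genus is at least two. Let $Y$ be obtained from $S^4$ by replacing a neighborhood of each 2-sphere component with $S^1\times B^3$. Let $L\subseteq Y$ be the union of the components other than $N$ and the spheres. Set
\[
E=Y\sm\nu L,\qquad E^+=E\cup\nu(\text{torus components of }L).
\]
Note that $N$ lies in the interior of $E$.

\begin{definition}\label{def:covered}
The link $F$ is \emph{symplectically covered} if there is a covering $p\colon\wt E\to E$, possibly infinite, such that:
\begin{enumerate}[(a)]
\item some component of $p^{-1}(N)$ is compact; and
\item every compact codimension zero submanifold $K\subseteq\wt E$ embeds in a closed symplectic 4-manifold $X$ with $b^+(X)\ge2$, in such a way that $p^*\theta|_K$ extends over $X$ for all $\theta\in H^2(E^+)$.
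\end{enumerate}
\end{definition}

A diffeomorphism of $S^4$ carrying one link to another preserves the genera of components. It therefore induces a diffeomorphism of triples $(E^+,E,N)$, so being symplectically covered is a diffeomorphism invariant of $(S^4,F)$.

\subsection{Symplectic sums along a tree}
We use two results of Gompf \cite[\S\S1--2]{Gom}.
\begin{enumerate}[(G1)]
\item Let $S$ and $S'$ be connected symplectic surfaces of equal area, with trivialized normal bundles, in two closed symplectic 4-manifolds. Glue their exteriors by the product of an orientation-preserving diffeomorphism $S\to S'$ and a reflection of the circle. The result is symplectic, with a product form on the neck and the original forms elsewhere. Symplectic surfaces that meet $S$ and $S'$ transversely and positively in corresponding points can be joined to form a symplectic surface.
\item Finitely many disjoint Lagrangian tori, each nonzero in rational homology, become symplectic after an arbitrarily small perturbation of the form.
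\end{enumerate}

\begin{lemma}\label{lem:tree}
Let $K$ be a compact oriented 4-manifold built from pieces $K_v$, indexed by the vertices of a finite tree. Each edge $e$ glues two pieces by a product map along a boundary face $R_e\times I$, where $R_e$ is a compact connected surface, and the faces are disjoint. Suppose that:
\begin{enumerate}[$(1)$]
\item each $K_v$ embeds, preserving orientation, in a closed symplectic 4-manifold $X_v$;
\item for each edge $e$ at $v$, there is a connected symplectic surface $S_{v,e}\subseteq X_v$ with a neighborhood $S_{v,e}\times D^2$ whose boundary contains the face as $R_e\times(\text{arc})$, and these neighborhoods miss one another and the interior of $K_v$;
\item the two surfaces belonging to an edge have equal genus, and $S_{v,e}\sm R_e$ is connected or empty.
\end{enumerate}
Then $K$ embeds in a symplectic sum $X$ of the $X_v$. A class $\theta\in H^2(K)$ extends over $X$ provided that each $\theta|_{K_v}$ extends to a class $\theta_v\in H^2(X_v)$ vanishing on every $S_{v,e}$ that is not equal to $R_e$.
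\end{lemma}

\begin{proof}
By (3), the identification of the two copies of $R_e$ extends to a diffeomorphism between the two closed surfaces. Add the vertices one at a time, multiplying the form on each new $X_v$ by a nonzero real number so that this diffeomorphism preserves orientation and total area. Apply (G1). After pushing each $K_v$ slightly inward away from its faces, the sum $X$ contains $K$.

The classes $\theta_v$ at the two ends of an edge take the same value on the summing surface. Indeed, either both values are zero or both equal $\theta[R_e]$. So they agree on the neck $S_{v,e}\times S^1$, and Mayer--Vietoris gives $\theta'\in H^2(X)$ that agrees with $\theta$ on each $K_v$. The difference $\theta'|_K-\theta$ is a sum of coboundaries of classes in $H^1(R_e)$. By (3), these classes extend over $S_{v,e}\times S^1$. Subtracting the coboundaries of the extensions from $\theta'$ gives an extension of $\theta$.
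\end{proof}

\section{A closed link containing a Hopf band}\label{sec:hopf}

\subsection{Two kinds of tangle}\label{sec:tangles}
Let $\Pi\subseteq S^2$ be a finite set of marked points, each labelled $+$ or $-$, and let $P=S^2\sm\nu\Pi$. We describe two ways to fill $(S^2,\Pi)$ with a tangle in a 3-ball.

\smallskip
\noindent\emph{Type I.} Let $r$ be a reflection of $S^2$ that preserves $\Pi$ and reverses all labels. The quotient of $S^2\times[0,1]$ by $(x,1)\sim(rx,1)$ is a ball. We call this identification \emph{folding}. The tangle is the image of $\Pi\times[0,1]$, together with the image of the equator of $S^2\times\{1\}$. Any diffeomorphism of $(S^2,\Pi)$ that commutes with $r$ extends over the ball and preserves the tangle.

\smallskip
\noindent\emph{Type II.} Suppose that $\Pi$ has three points of each sign. Call a simple closed curve $e$ \emph{of type II} if its two sides carry the labels $(+,+,-)$ and $(+,-,-)$. Attach a 3-dimensional 2-handle to $S^2\times[0,1]$ along $e\times\{1\}$. This creates two inner boundary spheres, each containing three marked points and one end of the cocore. Label these ends so that each sphere has two points of each sign, and fold each sphere by a label-reversing reflection. The result is a ball. The tangle consists of $\Pi\times[0,1]$, the cocore, and the two equators. The Dehn twist $\tau_e$ extends over this ball and preserves the tangle, by rotating the parallel disks of the 2-handle about the cocore.

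\smallskip
In both cases, each arc of the tangle joins a positive point of $\Pi$ to a negative one. The exterior of the tangle is obtained from $P\times[0,1]$ by gluing disjoint connected subsurfaces of $P\times\{1\}$ in pairs. These subsurfaces are the slightly shrunken hemispheres, with neighborhoods of the marked points removed; in type II, we use the whole 2-handle as the neighborhood of the cocore. Every complementary component of such a subsurface meets $\partial P$.

\begin{lemma}\label{lem:lantern}
Suppose that $\Pi$ has three points of each sign. Let $\Gamma$ be the subgroup of the pure mapping class group of $(S^2,\Pi)$ generated by:
\begin{enumerate}[$(1)$]
\item the elements $\tau_e\tau_{re}^{-1}$, where $r$ is a label-reversing reflection and $e$ lies in one of its hemispheres; and
\item the twists about curves of type II.
\end{enumerate}
Then $\Gamma$ contains the twist about any curve enclosing exactly two points, both positive.
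\end{lemma}

Here reflections are taken up to conjugation by diffeomorphisms. The elements in (1) commute with $r$, so each generator of $\Gamma$ extends over one of our tangles.

\begin{proof}
The generating set is invariant under conjugation, so $\Gamma$ is normal. We work modulo $\Gamma$. Call a curve \emph{mixed} if it bounds a disk containing one point of each sign. Every mixed curve $e_1$ belongs to a triple $e_1,e_2,e_3$ of mixed curves bounding disjoint disks. Any two of these are exchanged by a label-reversing reflection, so $\tau_{e_1}\equiv\tau_{e_2}\equiv\tau_{e_3}$.

Consider the four-holed sphere bounded by $e_1$, $e_2$ and the two marked points inside $e_3$. The lantern relation reads $\tau_{e_1}\tau_{e_2}=\tau_{e_3}\tau_{e'}\tau_{e''}$, where $e'$ and $e''$ are of type II. Hence $\tau_{e_1}^2\equiv\tau_{e_1}$, and every mixed twist lies in $\Gamma$.

Finally, let $e$ enclose two positive points, and enlarge its disk to include one negative point. The lantern relation in the larger disk expresses a twist of type II as the product of $\tau_e$ and two mixed twists. So $\tau_e\in\Gamma$.
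\end{proof}

\begin{lemma}\label{lem:ambient}
Take an oriented $S^2$-bundle over a compact planar surface, and fill each boundary component with a $B^3$-bundle over the circle. Surgery on the cores of all but one of the fillings gives $S^4$. Surgery on the cores of all but two gives $S^1\times S^3$, with $\pi_1$ generated by either remaining core.
\end{lemma}

\begin{proof}
We use the framings given by trivializations of the fillings. Each surgery then replaces a filling by $D^2\times S^2$, extending the sphere bundle over a disk. What remains is either $(D^2\times S^2)\cup(S^1\times B^3)$ or an oriented $S^3$-bundle over the circle.
\end{proof}

\subsection{Construction of the link}\label{sec:aux}
Let $\Pi$ have three points of each sign. Over a disk $\Delta\subseteq\C$, consider the surface in $\Delta\times S^2$ consisting of four horizontal disks and the annulus
\[
\{(\zeta,\xi)\mid \xi^2=\zeta^2-\varepsilon\},
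\]
whose two sheets are both labelled $+$. This annulus is the positive Hopf band. It has two branch points over $\Delta$, and the monodromy around $\partial\Delta$ is the twist about a curve enclosing two positive points. Its core
\[
\alpha=\{\zeta\in\R,\ \xi\in i\R,\ |\zeta|^2+|\xi|^2=\varepsilon\}
\]
bounds the disk $\{\zeta\in\R,\ \xi\in i\R,\ |\zeta|^2+|\xi|^2\le\varepsilon\}$, whose interior misses the surface. We call this disk the \emph{thimble}.

By Lemma~\ref{lem:lantern}, the monodromy around $\partial\Delta$ is a product of generators of $\Gamma$ and their inverses. So we can extend this picture to a surface $A$ in an $S^2$-bundle over a compact planar surface $B_0\supseteq\Delta$, with no further branch points, such that the monodromy around each boundary circle extends over a tangle of type I or II. Inserting circles with trivial monodromy if necessary, we assume that $B_0$ has at least three boundary components.

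Fill each boundary component with the mapping torus of its tangle. This gives a closed oriented 4-manifold $Y_0$ and a closed surface $L_0\subseteq Y_0$. Orient the sheets of $A$ by the orientation of $B_0$ times their labels. Since the arcs of the tangles join opposite labels, this shows that $L_0$ is orientable. Its components are tori, swept out by the equators, and surfaces of negative Euler characteristic.

Let $W$ be the exterior of $A$ in the sphere bundle. The exterior $E_0$ of $L_0$ is obtained from $W$ by gluing boundary faces in pairs, fiberwise over $\partial B_0$. We call these the \emph{fibered faces}. Each is the mapping torus of one of the subsurfaces $R\subseteq P$ of Section~\ref{sec:tangles}. We also single out the \emph{torus face} $T^2\times I\subseteq\partial W$, which is the normal circle bundle of $A$ over an annular neighborhood of $\alpha$.

\subsection{Symplectic embeddings}
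Let $\wt W$ be the pullback of $W$ to the universal cover $\wt B_0$. In $\wt W$, each lift of the torus face maps homeomorphically, and each lift of a fibered face is a product $R\times\R$.

\begin{lemma}\label{lem:hopf}
Let $D\subseteq\wt B_0$ be a compact disk whose boundary misses the lifts of $\Delta$, and let $W_D\subseteq\wt W$ be the part over $D$. Choose finitely many disjoint arcs in $\partial D$. Then $W_D$ embeds, preserving orientation, in a closed symplectic 4-manifold $X_D$ that contains the following symplectic surfaces:
\begin{enumerate}[$(1)$]
\item for each chosen arc $I$, a genus five surface $S=P\cup_\partial P$, with a neighborhood $S\times D^2$ meeting $W_D$ in $P\times I$;
\item for each lift of the torus face in $W_D$, a torus with a neighborhood $T^2\times D^2$ meeting $W_D$ in that face.
\end{enumerate}
These neighborhoods are disjoint. Every class in $H^2(W_D)$ extends to a class on $X_D$ that vanishes on the surfaces in $(1)$.
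\end{lemma}

\begin{proof}
The part $A_D\subseteq D\times S^2$ of $A$ over $D$ is a six-sheeted branched cover of $D$. All its branch points are simple and positive, meaning that they are modelled on $\xi^2=\zeta$. The labels play no role in this proof. We can find a section disjoint from $A_D$ by constructing it first near a tree joining the branch values. So we may assume that $A_D\subseteq D\times\C$. Enlarge $D$ to a disk $D'$, adding positive branch points so that the part of the surface over $D'\sm D$ is connected.

By Rudolph \cite{Rud}, such a positive braided surface is the part of an algebraic curve, of degree six in $\xi$, lying over a disk in the $\zeta$-plane. After a small perturbation, it is part of a smooth curve $C\subseteq\mathbb{CP}^1\times\mathbb{CP}^1$. By construction $C\sm A_D$ is connected, so $H_1(A_D)\to H_1(C)$ is injective. Blow up points of $C$ not lying over $D'$ until $C$ has self-intersection zero, and call the resulting simply connected surface $Z$.

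Let $X_D$ be the symplectic sum of two copies of $Z$ along the identity map of $C$. It contains $W_D$ in the first copy. Over a point just outside $D$, the two sphere fibers each meet $C$ positively in six points. By (G1) they join to a symplectic surface $P\cup_\partial P$. These surfaces form a family over a collar of $\partial D$, so they are homologous and have trivial normal bundles. This gives (1).

The normal circle bundle over a curve in $C$ is a \emph{rim torus}. Rim tori can be realized as Lagrangian tori in the neck. The exact sequence of the pair $(D\times S^2,W_D)$ shows that the rim torus construction gives an isomorphism $H_1(A_D)\cong H_2(W_D)$. Since $H_3(Z)=0$ and $[C]\neq0$, the map $H_2(C\times S^1)\to H_2(Z\sm\nu C)$ is injective. Mayer--Vietoris then shows that $H_2(Z\sm\nu C)\to H_2(X_D)$ is injective. Consequently $H_2(W_D)$ injects into $H_2(X_D)$.

The symplectic class vanishes on the image of $H_2(W_D)$ and is positive on $S$. So $[S]$ is not in this image, which proves the statement about cohomology.

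Finally, $A_D$ consists of six disks and one band for each branch point. A lift of $\alpha$ runs once over each of two bands, so it is nonzero in $H_1(A_D)$. Its rim torus is therefore homologically essential. Place these rim tori in the neck just outside $W_D$ and apply (G2) to obtain (2). The surfaces in (1) stay symplectic under a small perturbation.
\end{proof}

\section{Construction of the surface links}\label{sec:construction}

Fix a presentation $G=\langle x_1,\dots,x_k\mid r_1,\dots,r_l\rangle$ with $k\ge1$, and let $\F$ be the free group on the $x_i$. Let $H\leq\F\times\F$ be generated by the elements $(x_i,x_i)$ and $(r_j,1)$, which we list as $h_1,\dots,h_m$. As observed by Mihailova \cite{Mih},
\begin{equation}\label{eq:mih}
(w,1)\in H\iff w=1\text{ in }G.
\end{equation}
Indeed, both coordinates of each generator have the same image in $G$, and conjugating the $(r_j,1)$ by diagonal elements yields $(w,1)$ for every $w$ in the normal closure of the relators.

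\subsection{An action on the marked sphere}
Let $r$ be the reflection of $S^2$ in the equator. In the open upper hemisphere, choose disks $D_1$ and $D_2$ that meet along a boundary arc containing a basepoint. Mark points $x_1,\dots,x_k,a$ in $D_1$, points $y_1,\dots,y_k,b$ in $D_2$, and one more point $z$ of the upper hemisphere outside both disks. Label these points $+$ and their mirror images $-$. From now on, $P$ denotes the exterior of all these marked points in $S^2$.

Let $P^+$ be the upper hemisphere with its marked points other than $z$ removed. Choose standard meridians, named after the marked points, so that
\[
\pi_1(P^+)=\langle x_1,\dots,x_k,a\rangle*\langle y_1,\dots,y_k,b\rangle
\]
and $ab$ is represented by a simple closed curve $c\subseteq D_1\cup D_2$ enclosing just $a$ and $b$.

Let $\rho(x_i,1)$ be a Dehn twist about the standard curve in $D_1$ enclosing $x_i$ and $a$. It conjugates $a$ by an element that equals $x_i^{\pm1}$ modulo the normal closure of $a$; we choose the sign of the twist so that the exponent is $-1$. Define $\rho(1,x_i)$ in $D_2$ in the same way, using $y_i$ and $b$. Extend these maps to the lower hemisphere so that they commute with $r$. The two families have disjoint supports, so we obtain a homomorphism
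\[
\rho\colon\F\times\F\to\operatorname{Diff}(S^2).
\]
Its image is the identity near the equator and near every marked point. Set $c_w=\rho(w,1)(c)$, so that $c_1=c$.

\begin{lemma}\label{lem:free}
If a positive power of $\rho(u,v)(c)$ is freely homotopic in $P^+$ to a power of $c$, then $u=v=1$.
\end{lemma}

\begin{proof}
Each $\rho(x_i,1)$ acts trivially on the first free factor modulo the normal closure of $a$. By induction on word length, $\rho(u,1)$ sends $a$ to $\tilde ua\tilde u^{-1}$, where $\tilde u$ becomes $u^{-1}$ upon setting $a=1$. The same holds in the second factor. So $\rho(u,v)(c)=(\tilde ua\tilde u^{-1})(\tilde vb\tilde v^{-1})$.

By abelianizing, the two powers in the statement have the same exponent. Conjugate cyclically reduced words of length at least two in a free product are cyclic permutations of each other. Hence $\tilde ua\tilde u^{-1}=a$ and $\tilde vb\tilde v^{-1}=b$. So $\tilde u$ and $\tilde v$ are powers of $a$ and $b$, and $u=v=1$.
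\end{proof}

\subsection{The link $F$}\label{sec:F}
Let $B$ be a planar surface with boundary circles $\partial_0,\partial_1,\dots,\partial_m,\partial_\infty$. Form the flat $S^2$-bundle over $B$ with holonomy $\rho(h_j)$ around $\partial_j$ for $1\le j\le m$, and trivial holonomy around $\partial_0$. Fix a flat trivialization over the union of a collar $\mathcal C$ of $\partial_0$ and an arc $\delta$ from $\partial_0$ to $\partial_\infty$.

Since the holonomy commutes with $r$, we can fold each boundary component fiberwise. This amounts to filling it with the mapping torus of a type I tangle. We obtain a closed oriented 4-manifold $Y_\rho$ containing an orientable surface $L_\rho$, whose exterior we denote by $E_\rho$. The surface $L_\rho$ consists of:
\begin{itemize}[leftmargin=.8cm]
\item a \emph{corner torus}, swept out by the equator, for each boundary circle of $B$;
\item a \emph{sheet} $\Sigma_x$ for each positive marked point $x$. This is a double of $B$, of genus $m+1\geq 2$.
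\end{itemize}

Choose disjoint circles $\beta$ and $\beta'$ in $\mathcal C$ parallel to $\partial_0$. The curve $\beta'\times\{z\}\subseteq\Sigma_z$ and the curve $\alpha\subseteq L_0$ both have neighborhoods $S^1\times B^3$ that meet the surface in $S^1\times(\text{diameter})$. Remove these neighborhoods and glue the boundaries, matching the surfaces, to form the \emph{circle sum}
\[
(Y,L)=(Y_\rho,L_\rho)\,\#_{S^1}\,(Y_0,L_0).
\]
The surface $L$ is orientable and has no sphere components. Its exterior $E$ is the union of $E_\rho$ and $E_0$ along the torus face $T^2\times I$ of $E_0$ and the corresponding torus face of $E_\rho$. The gluing may be twisted by rotations about the diameter. We choose it so that the boundary of the thimble is identified with a curve $\beta'\times\{pt\}$.

\begin{lemma}\label{lem:sphere}
Surgery on finitely many disjoint circles in $Y\sm L$ produces $S^4$. The circles lie in the fillings over $\partial_1,\dots,\partial_m$ and over $\partial B_0$.
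\end{lemma}

\begin{proof}
By general position the cores of the fillings miss the surfaces. By Lemma~\ref{lem:ambient}, surgery on such cores turns $Y_0$ into $S^4$ and $Y_\rho$ into $S^1\times S^3$, with $\beta'\times\{z\}$ generating the fundamental group. Homotopic circles in a 4-manifold are isotopic. So the circle sum becomes $(S^1\times B^3)\cup(D^2\times S^2)=S^4$.
\end{proof}

Let $\gamma$ be the copy of $c$ in the fiber over a point of $\delta$ close to $\partial_\infty$. Inside a thin neighborhood $\gamma\times B^3$, take the torus $\gamma\times S^1$ and add trivial handles until its genus exceeds that of every component of $L$. Call the result $N$. Then $\pi_1(N)$ maps onto $\pi_1(\gamma\times B^3)$. Define
\[
F=L\cup N\cup(\text{the belt spheres of the surgeries in Lemma~\ref{lem:sphere}})\subseteq S^4.
\]
The spaces $Y$, $L$, $E$ and $N$ are exactly those associated with $F$ in Section~\ref{sec:obstruction}.

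\subsection{The links $F_w$}
For a word $w$, let
\[
T_w=\beta\times c_w\subseteq\mathcal C\times P\subseteq E,
\]
with the product framing and the basis $\beta,c_w$. Perform knot surgery on $T_w$. The curve $c_w$ bounds a disk in the upper hemisphere, so Lemma~\ref{lem:smooth} identifies the resulting ambient manifold with $S^4$. We define $F_w$ to be the image of $F$ under this identification. The spaces associated with $F_w$ in Section~\ref{sec:obstruction} are the knot surgeries of $E$ and $E^+$ along $T_w$, which we denote by $E_w$ and $E_w^+$.

\begin{proposition}\label{prop:top}
Every $F_w$ is topologically ambiently isotopic to $F$. Moreover, the curve $\beta\times\{pt\}$ on the boundary of $\nu T_w$ is null-homotopic in $E\sm\nu T_w$.
\end{proposition}

\begin{proof}
An annulus of the form $S^1\times(\text{arc})$ in $\mathcal C\times P$ joins this curve to the boundary of the thimble. Together they form an embedded disk that misses $F$. Lemma~\ref{lem:top} gives a homeomorphism of $S^4$ that carries $F_w$ to $F$. It is the identity on some ball, so it is isotopic to the identity by the Alexander trick.
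\end{proof}

\begin{proposition}\label{prop:smooth}
If $w=1$ in $G$, then $F_w$ is smoothly isotopic to $F_1$.
\end{proposition}

\begin{proof}
Cap $\partial_0$ with a disk $D_0$, over which the flat bundle extends. By \eqref{eq:mih}, some loop in $B\cup D_0$ has holonomy $\rho(w,1)$. Choose an isotopy of $B\cup D_0$ that drags the disk $D_0\cup\mathcal C$ around this loop and returns it by the identity. We may support it away from collars of the remaining boundary circles, and we may assume that $N$ and the surgery circles lie over those collars.

Lift the isotopy using the flat connection. Its final map preserves the sheets, is the identity over those collars, and equals $\mathrm{id}\times\rho(w,1)$ over $\mathcal C$. Since $\rho(w,1)$ commutes with $r$, the map descends to $Y_\rho$. Since $\rho(w,1)$ is the identity near $z$, it extends by the identity over the circle sum.

We obtain an orientation-preserving diffeomorphism of $(S^4,F)$ that carries $T_1$ to $T_w$, respecting framings and bases. It induces an orientation-preserving diffeomorphism $(S^4,F_1)\to(S^4,F_w)$. The restriction of this map to a ball containing $F_1$ is isotopic to the inclusion, by the disk theorem. So the links are smoothly isotopic.
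\end{proof}

\begin{lemma}\label{lem:effective}
A triangulation of $(S^4,F_w)$ can be computed from $w$.
\end{lemma}

\begin{proof}
Cut $(S^4,F_1)$ along the two copies of $S^1\times S^2$ lying over the boundary of an annular neighborhood of $\beta$. The pair $(S^4,F_w)$ is obtained by regluing both with $\mathrm{id}\times\rho(w,1)$. Triangulate the cut-open pair once and for all. For each letter $x_i^{\pm1}$, also triangulate the mapping cylinder of $\mathrm{id}\times\rho(x_i^{\pm1},1)$, compatibly with the marked points and with the given boundary triangulations. Inserting these cylinders in the order dictated by $w$ gives the required triangulation.
\end{proof}

\section{Distinguishing the links}\label{sec:distinguish}

\subsection{The empty word}

\begin{proposition}\label{prop:no}
The link $F_1$ is not symplectically covered.
\end{proposition}

\begin{proof}
Choose an arc $\eta$ in the upper hemisphere from $a$ to $x_1$ that crosses $c$ once and misses the other marked points. After folding, $\delta\times(\eta\cup r\eta)$ becomes an annulus with boundary on $\Sigma_a\cup\Sigma_{x_1}$. It misses the region of the circle sum and meets $T_1$ transversely in one point. These two sheets are not tori, so the annulus is dual to a class in $H^2(E^+)$ that is nonzero on $T_1$. Pull it back by the collapse map to $\theta\in H^2(E_1^+)$. Then $\theta$ is nonzero on $S^1\times\mu\subseteq Q_J$.

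Suppose that $p\colon\wt E\to E_1$ satisfies Definition~\ref{def:covered}. By (a), some positive power of $\gamma$ has a closed lift. The loop $\gamma$ is freely homotopic to $s=\beta+c$, because $\beta$ is null-homotopic. So some positive power of $s$ has a closed lift too.

By Lemma~\ref{lem:top}, each component of $p^{-1}(Q_J)$ is the product of $V_J$ with a connected cover of $S^1$. Therefore one component is a copy $K$ of $Q_J$, and $p^*\theta$ is nonzero on its torus $S^1\times\mu$. By (b), $K$ embeds in a closed symplectic manifold with $b^+\geq2$ in which this torus is homologically essential. This contradicts Proposition~\ref{prop:sw}.
\end{proof}

\subsection{A covering space of $E$}
We construct one cover of $E$, which will serve for all nontrivial words.

Let $\wh B$ be the double of $B$. The double cover of $Y_\rho$ branched along the corner tori consists of two copies of the sphere bundle over $B$, glued by $r$. Reparametrize the second copy by $r$. The branched cover then becomes the pullback of the flat bundle under the fold map $\wh B\to B$. Removing the sheets leaves a flat $P$-bundle over $\wh B$ with holonomy group $\rho(H)$.

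Let $\wt B\to\wh B$ be the regular cover defined by the normal closure of $\beta$. Over $\wt B$, the flat bundle is trivial. To define a cover $\wt P\to P$, fill in the holes at $z$ and $rz$, take the cover associated with the cyclic subgroup $\langle c\rangle$, and remove the preimages of the two filling disks. We obtain a map
\[
\wt B\times\wt P\longrightarrow Y_\rho\sm\nu(\text{sheets})\subseteq E^+ .
\]
Deleting a neighborhood of the preimage of the corner tori gives a covering $\wt E_\rho\to E_\rho$. The curve $\beta'$ and the meridians of $z$ and $rz$ lift homeomorphically. Hence so does the torus face.

Now assemble copies of $\wt E_\rho$ and $\wt W$ along a tree. Start with one copy of $\wt E_\rho$. At each free lift of a face, attach a new copy of $\wt E_\rho$ or $\wt W$, as appropriate, along a lift of the matching face. Then repeat. The gluing maps lift, because torus faces are covered trivially and fibered faces are covered by $R\times\R$. The result is a covering $p\colon\wt E\to E$.

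\begin{lemma}\label{lem:lifts}
The surface $N$ has a compact lift to $\wt E$. If $w\ne1$ in $G$, then every component of $p^{-1}(T_w)$ is a cylinder on which $\beta$ lifts to a closed curve.
\end{lemma}

\begin{proof}
The curve $\gamma$ is a copy of $c$, which lifts to a closed curve in $\wt P$. So $\gamma\times B^3$ has a homeomorphic lift, and this contains a lift of $N$.

In $\wt B\times P$, each lift of $T_w$ is the product of a homeomorphic lift of $\beta$, or of its mirror image, with a curve $\rho(h)(c_w)$ or $r\rho(h)(c_w)$, where $h\in H$. Suppose that a positive power of such a curve has a closed lift to $\wt P$. Then that power is freely homotopic to a power of $c$ after $z$ and $rz$ are filled in. Fold onto the upper hemisphere and apply Lemma~\ref{lem:free}. This gives $h\cdot(w,1)=1$, so $w=1$ in $G$ by \eqref{eq:mih}.
\end{proof}

\begin{lemma}\label{lem:embed}
The covering $p\colon\wt E\to E$ satisfies condition {\upshape(b)} of Definition~\ref{def:covered}.
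\end{lemma}

\begin{proof}
A compact subset of $\wt E$ lies over a finite subtree, which we may assume contains a copy of $\wt E_\rho$. For each vertex $v$ of the subtree we choose a compact piece $K_v$ containing the corresponding part of the subset.
\begin{itemize}[leftmargin=.8cm]
\item For a copy of $\wt W$, take $K_v=W_D$, where $D$ is a large disk meeting each boundary line of $\wt B_0$ in a connected set.
\item For a copy of $\wt E_\rho$, fill the lifts of the corner tori back in and take $K_v=B_v\times P_v$. Here $B_v\subseteq\wt B$ and $P_v\subseteq\wt P$ are large compact connected subsurfaces, each with nonempty boundary.
\end{itemize}
Choose the pieces large enough that adjacent ones share a whole torus face or a face $R\times I$. Their union $K$ contains our compact subset, and the restriction of $p$ to this subset extends to a map $K\to E^+$. So it suffices to embed $K$ in such a way that every class in $H^2(K)$ extends. We verify the hypotheses of Lemma~\ref{lem:tree}.

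Shortening the interval in a face $R\times I$ does not change $K$ up to diffeomorphism. We may therefore assume that the faces of this kind in each $W_D$ lie over disjoint arcs of $\partial D$. Lemma~\ref{lem:hopf} supplies $X_v=X_D$, the summing surfaces, and the extensions of cohomology classes. The complement of $R$ in $P\cup_\partial P$ is connected, since every component of $P\sm R$ meets $\partial P$.

For a piece $B_v\times P_v$, embed each factor in a closed surface with connected complement of positive genus. Let $X_v$ be the product of the two closed surfaces, with a product symplectic form inducing the given orientation. Each embedding is injective on $H_1$, so every class in $H^2(B_v\times P_v)$ extends over $X_v$ by the K\"unneth formula.

A torus face of this piece is an annulus in $B_v$ times a boundary circle of $P_v$. Pushing that circle slightly outside $P_v$ gives a Lagrangian torus adjacent to the face. The core of the annulus and the boundary circle project to homologically nontrivial curves in $\wh B$ and $P$. So the torus is homologically essential in $X_v$. Apply (G2) to make these tori symplectic.

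Lemma~\ref{lem:tree} now gives the required embedding $K\subseteq X$. The product of two spare handles in the closed surfaces survives in $X$ and contains two hyperbolic pairs of tori. Hence $b^+(X)\ge2$.
\end{proof}

\subsection{Nontrivial words}

\begin{proposition}\label{prop:yes}
If $w\neq1$ in $G$, then $F_w$ is symplectically covered.
\end{proposition}

\begin{proof}
Pull back $\wt E$ along the collapse map $E_w\to E$ to obtain a cover $\wt E_w\to E_w$. By Lemma~\ref{lem:lifts}, it satisfies (a). The same lemma shows that each lift of the neighborhood $Q_U$ of $T_w$ is a copy of $\R\times V_U$, since $\mu=\beta$ lifts to a closed curve and no positive power of $s$ does. The space $\wt E_w$ is obtained from $\wt E$ by replacing each of these with $\R\times V_J$.

A compact codimension zero submanifold $K\subseteq\wt E_w$ meets finitely many of the pieces $\R\times V_J$, each in a bounded set. By Lemma~\ref{lem:cylinder}, there is an embedding $j\colon K\to\wt E$ that is the identity outside these pieces and is homotopic to the lifted collapse map. Every class in $H^2(E_w^+)$ is pulled back from some $\theta\in H^2(E^+)$, so its restriction to $K$ is $j^*p^*\theta$. Condition (b) now follows from Lemma~\ref{lem:embed} applied to $j(K)$.
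\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The construction is algorithmic by Lemma~\ref{lem:effective}. Part (i) is Proposition~\ref{prop:top}, and part (ii) is Proposition~\ref{prop:smooth}. If $w\neq1$ in $G$, then $F_w$ is symplectically covered and $F_1$ is not, by Propositions~\ref{prop:yes} and~\ref{prop:no}. So no diffeomorphism of $S^4$ carries one to the other, which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:undecidable}]
Choose $G$ with unsolvable word problem. An algorithm recognizing the smooth isotopy class of $F_1$ among the links $F_w$ would decide whether $w=1$ in $G$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
If two triangulated pairs are PL homeomorphic, a search through subdivisions eventually confirms it. Suppose the $F_w$ fell into finitely many diffeomorphism classes. Running this search simultaneously against one representative of each class would solve the word problem. This proves (i).

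The words equal to $1$ in $G$ are recursively enumerable, so the words not equal to $1$ are not. The words for which a given computable invariant separates $F_w$ from $F_1$ form a recursively enumerable set of nontrivial words. This set must therefore omit some nontrivial word, which proves (ii).

For (iii), apply the same argument to the words for which ZFC proves the two triangulated pairs inequivalent. These words are nontrivial if ZFC is consistent, because ZFC can verify any PL homeomorphism.
\end{proof}

\end{document}
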